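\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CS}{\mathcal{C}\Sigma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Tri}{\mathcal{S}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cons}[theorem]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic spaces in the curve graph]{Hyperbolic spaces of optimal dimension in the curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

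\begin{abstract}
We find the largest dimension of a real hyperbolic space that embeds quasi-isometrically in the curve graph of $\Sigma_{0,p}$, $\Sigma_{1,p}$ or $\Sigma_{2,0}$: it equals the complexity of the surface. For every other surface we embed a hyperbolic space whose dimension is at least the absolute value of the Euler characteristic, and we show that this is optimal up to a factor of two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\Sigma=\Sigma_{g,p}$ be the connected orientable surface of genus $g$ with $p$ punctures. Its complexity $\xi(\Sigma)=3g-3+p$ is always assumed to be at least $2$. Write $\CS$ for the curve graph and $\Mod(\Sigma)$ for the mapping class group.

Given $\Sigma$, for which $m$ does real hyperbolic space $\HH^m$ embed quasi-isometrically in $\CS$? Our answer involves two numbers:
\[
\begin{array}{c|c|c}
 & k(\Sigma) & \vcd(\Sigma)\\ \hline
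g=0 & p-3 & p-3\\
g\ge1,\ p\ge1 & 2g-2+p & 4g-4+p\\
p=0 & 2g-1 & 4g-5
\end{array}
\]
By Harer \cite{Harer}, the curve complex is homotopy equivalent to a wedge of spheres of dimension $k(\Sigma)-1$, and $\vcd(\Sigma)$ is the virtual cohomological dimension of $\Mod(\Sigma)$. We prove the following.

\begin{theorem}\label{thm:lower}
There is a quasi-isometric embedding $\HH^{k(\Sigma)}\to\Mod(\Sigma)$ whose composition with an orbit map $\Mod(\Sigma)\to\CS$ is also a quasi-isometric embedding.
\end{theorem}

\begin{theorem}\label{thm:upper}
If $m\geq 2$ and $\HH^m$ embeds quasi-isometrically in $\CS$, then $m\le\vcd(\Sigma)$.
\end{theorem}

In genus zero, in genus one, and for the closed surface of genus two, we have $k(\Sigma)=\vcd(\Sigma)=\xi(\Sigma)$. So the two theorems settle the problem for these surfaces.

\begin{corollary}\label{cor:sharp}
Suppose $g\le1$ or $(g,p)=(2,0)$, and let $m\ge2$. Then $\HH^m$ embeds quasi-isometrically in $\CS$ if and only if $m\le\xi(\Sigma)$.
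\end{corollary}

For the remaining surfaces we do not determine the largest $m$ exactly. Our bounds differ by less than a factor of two, since $\vcd(\Sigma)<2k(\Sigma)$.

\subsection{Previous results}

The closest earlier work is the following theorem of Leininger and Schleimer.

\begin{theorem}[\cite{LS}, Theorem 1.1 and Corollary 1.3]
For every $m\geq2$ there is a surface $S$ such that $\HH^m$ embeds almost isometrically, with quasi-convex image, in a thick part of the Teichm\"uller space of $S$. Hence $\HH^m$ embeds quasi-isometrically in the curve graph of $S$.
\end{theorem}

Their surfaces are built for the purpose, by an induction on $m$ that uses marked points and branched covers. Theorem \ref{thm:lower} applies to every surface and gives a dimension linear in the complexity. It too yields an embedding in a thick part of Teichm\"uller space, because the orbit map to $\CS$ coarsely factors through that space by coarsely Lipschitz maps. Unlike theirs, this embedding is only quasi-isometric. The case $m=2$ of our problem is \cite[Question 1.4]{Wright}, and it is included here since $k(\Sigma)\ge2$.

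As for upper bounds, Theorem \ref{thm:upper} in genus zero already follows from Gabai's computation of the dimension of $\partial\CS$ \cite{Gabai}. In positive genus, the bound of Bestvina and Bromberg on asymptotic dimension \cite{BB} gives $m\le\vcd(\Sigma)+1$. We lower this by one, as Corollary \ref{cor:sharp} requires in genus one.

\subsection{Organization of the proof}

Our main tool comes from the work of Heinonen, Klein-Seetharaman and Sun on spheres in the curve graph \cite[Section 3.5]{HKS}, which builds on \cite{Wright} and has higher dimensional successors such as \cite{CP}. They first construct a preliminary path near a curve $a$, and then apply a high power of the Dehn twist about $a$. The Bounded Geodesic Image Theorem forces geodesics from the twisted vertices back to the center to pass next to $a$.

We treat a cube $Q$ of dimension $k(\Sigma)-1$ in this way, infinitely many times. Each stage starts with a preliminary map of $Q$ (Section \ref{sec:prelim}), and then twists it about multicurves by powers that vary from point to point (Section \ref{sec:twist}). Every point of $Q$ traces out a quasi-geodesic ray, and two rays diverge as soon as their twisting powers differ by a definite amount.

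The difficulty is that every stage brings many parts of $Q$ together, and pulling them apart forces a finer subdivision, which creates more parts. We break this circle in Section \ref{sec:lower}. Twists about $k(\Sigma)$ disjoint curves span a flat with one more dimension than $Q$. In this flat we place the parts along hyperplanes in general position. The number of parts that remain together is then bounded independently of the size of the twists, and a fixed number of further stages separates them.

Some ingredients are borrowed from metric geometry. Bounded multiplicity at all scales is modelled on the regular maps of David and Semmes \cite{DS}. Separating points by colorings, one scale at a time, goes back to Assouad \cite{Assouad}. The final limiting argument is that of Bonk and Kleiner \cite{BK}.

In Section \ref{sec:upper} we prove Theorem \ref{thm:upper} by lifting an arbitrary embedding from $\CS$ to $\Mod(\Sigma)$.

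\subsection{Motivation}

A subgroup of $\Mod(\Sigma)$ is convex cocompact exactly when it is finitely generated and its orbit map to $\CS$ is a quasi-isometric embedding \cite{KL}. Our problem is therefore the coarse form of asking which closed hyperbolic manifold groups occur as convex cocompact subgroups of a given mapping class group. The embeddings constructed here are not equivariant. They show that there is no coarse obstruction up to dimension $k(\Sigma)$.

\section{Annular projections and chains of large twists}

From now on $G=\Mod(\Sigma)$ is the orientation preserving mapping class group, $g$ denotes an element of $G$, and $d_G$ is a left invariant word metric. We fix a curve $c$. The distance in $\CS$ is denoted by $d$, and it is Gromov hyperbolic \cite{MMI}. We also write $\CS$ for the curve complex. Two curves \emph{cross} if their distance is at least $2$, and $T_a$ is the left Dehn twist about $a$.

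If $x$ and $y$ cross $a$, let $d_a(x,y)$ be the diameter of the union of their projections to the annulus with core $a$. We use three standard properties \cite[Section 2]{MMII}.
\begin{enumerate}
\item[(P1)] $d_a$ satisfies the triangle inequality, and $d_{ga}(gx,gy)=d_a(x,y)$.
\item[(P2)] For fixed $x$ and $y$, the number $d_a(x,y)$ is bounded independently of $a$.
\item[(P3)] There is a constant $C_0$ with the following property. Let $W=\prod_{b\in\sigma}T_b^{t_b}$, where $\sigma$ is a multicurve and $t_b\ge0$. Let $a$ cross no curve of $\sigma$, and put $t_a=0$ if $a\notin\sigma$. Then $|d_a(x,Wx)-t_a|\le C_0$ for every $x$ crossing $a$.
\end{enumerate}
For (P3), recall that algebraic intersection number of arcs in the annular cover is additive and computes distance, both up to a bounded error. So $W$ moves all arcs by nearly the same amount. On a curve that crosses $a$ and misses $\sigma-\{a\}$, it acts as $T_a^{t_a}$.

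We next recall the Bounded Geodesic Image Theorem.

\begin{theorem}[\cite{MMII}, Theorem 3.1]\label{BGI}
There is a constant $M$ such that the following holds for every proper essential subsurface $Y$, annuli included. If all vertices of a geodesic in $\CS$ cut $Y$, then the projection of the geodesic to $Y$ has diameter at most $M$.
\end{theorem}

Thus if $d_a(x,y)>M$, every geodesic from $x$ to $y$ comes within distance $1$ of $a$. In particular,
\begin{equation}\label{eq:shield}
d(x,a)\ge d(x,y)+2\quad\Longrightarrow\quad d_a(x,y)\le M.
\end{equation}
The next lemma is a well known consequence.

\begin{lemma}\label{lem:chain}
Let $z_0,\dots,z_r$ be curves with $r\geq1$. Suppose that consecutive curves are at distance at least $3$, and that $d_{z_i}(z_{i-1},z_{i+1})>2M$ for $0<i<r$. Then
\[
d(z_0,z_r)\ge d(z_0,z_{r-1})+d(z_{r-1},z_r)-2 .
\]
Consequently $d(z_0,z_r)\ge r$.
\end{lemma}

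\begin{proof}
The case $r=1$ is trivial. Assume the inequality for $r$. If a vertex of a geodesic from $z_0$ to $z_{r-1}$ were within distance $1$ of $z_r$, we would have
\[
d(z_0,z_r)\le d(z_0,z_{r-1})-d(z_{r-1},z_r)+2,
\]
and so $d(z_{r-1},z_r)\le2$. Hence there is no such vertex, and $d_{z_r}(z_0,z_{r-1})\le M$. It follows that $d_{z_r}(z_0,z_{r+1})>M$. A geodesic from $z_0$ to $z_{r+1}$ therefore comes within distance $1$ of $z_r$, which gives the inequality for $r+1$.
\end{proof}

\section{Preliminary cubes}\label{sec:prelim}

Put $n=k(\Sigma)-1$, so that $1\le n\le\xi(\Sigma)-1$. Let $Q=[0,1]^n$, with the supremum norm $|\cdot|$.

\subsection{Organization}
The goal of this section is Proposition \ref{prop:prelim}, which moves a coarse map $Q\to G$ a prescribed distance in the curve graph. It gives no control over the direction of motion. That control will come from twisting.

\subsection{Definitions}

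A \emph{scale} is a number $s$ such that $1/s$ is a positive integer. An \emph{$s$-cube} is a closed cube of the grid of side $s$ in $Q$. Let $\Delta_s$ be the standard triangulation of this grid. Its $n$-simplices are obtained by starting at a vertex and increasing the $n$ coordinates by $s$, one at a time, in some order. Give the vertex $s(z_1,\dots,z_n)$ the \emph{color} $z_1+\dots+z_n \bmod (n+1)$. The vertices of any simplex have distinct colors.

\begin{definition}
A function $f:Q\to G$ is \emph{$(s,A)$-controlled} if $d_G(f(x),f(y))\le A$ whenever $|x-y|\le s$.
\end{definition}

\begin{definition}
Let $P_A$ be the simplicial complex with vertex set $G\times\mathbb{Z}/(n+1)$, in which a set of vertices spans a simplex if its second coordinates are distinct and its first coordinates are pairwise at distance at most $A$.
\end{definition}

The complex $P_A$ is locally finite and has dimension $n$. The group $G$ acts freely on its simplices, with finitely many orbits. An $(s,A)$-controlled function $f$ defines a simplicial map
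\[
\hat f:\Delta_s\to P_A,\qquad v\mapsto (f(v),\text{color of }v),
\]
which is injective on each simplex. If $x$ lies in a simplex $\tau$ of $\Delta_s$, then $f(x)^{-1}\hat f(\tau)$ lies in a finite subcomplex of $P_A$ that depends only on $A$.

\subsection{Preliminary cube construction}

\begin{proposition}\label{prop:prelim}
There is a constant $A_1=A_1(\Sigma)$ as follows. For every $A$ there is $D=D(A)$ such that for every positive integer $L$ there are integers $B$ and $\Lambda\ge2$, depending only on $A$ and $L$, with the following property. For every scale $s$ and every $(s,A)$-controlled $f$, there is an $(s/\Lambda,A_1)$-controlled $e$ such that for all $x\in Q$:
\begin{enumerate}
\item $d_G(f(x),e(x))\le B$;
\item $|d(f(x)c,e(x)c)-L|\le D$.
\end{enumerate}
\end{proposition}

What matters is that $A_1$ does not depend on $A$, and $D$ does not depend on $L$. We need three known results. Let $\Teich$ be Teichm\"uller space, and let $\sys(X)$ be a shortest curve on $X\in\Teich$.

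\begin{theorem}[\cite{Gabai}, \cite{Klarreich}]\label{thm:gabai}
The Gromov boundary $\partial\CS$ is $(\xi(\Sigma)-2)$-connected.
\end{theorem}

\begin{theorem}[\cite{MMI}, Section 2]\label{thm:shadow}
The image under $\sys$ of a Teichm\"uller geodesic from $X$ to $X'$ lies in a uniformly bounded neighborhood of a geodesic from $\sys(X)$ to $\sys(X')$.
\end{theorem}

\begin{fact}\label{fact:siegel}
There is an open set $\Omega\subset\Teich$ such that $G\Omega=\Teich$, the set $\mathcal E=\{g:g\Omega\cap\Omega\neq\emptyset\}$ is finite, and $\sys(\Omega)$ is bounded.
\end{fact}

Indeed, for each of the finitely many types of pants decomposition, take an open box in Fenchel--Nielsen coordinates defined by upper bounds on the lengths and on the absolute values of the twist angles. Let $\Omega$ be the union of these boxes. By Bers' theorem $G\Omega=\Teich$ if the bounds are large. The boxes have compact closure in Harvey's bordification of $\Teich$, on which $G$ acts properly discontinuously \cite{Harvey,Ivanov}, so $\mathcal E$ is finite. On each box a fixed curve has bounded length, so $\sys(\Omega)$ is bounded.

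\begin{proof}[Proof of Proposition \ref{prop:prelim}]
Choose a function $\omega:\Teich\to G$ with $X\in\omega(X)\Omega$ for all $X$. Then $d(\sys(X),\omega(X)c)$ is uniformly bounded. If $X$ and $X'$ lie in a common translate of $\Omega$, then $\omega(X)^{-1}\omega(X')\in\mathcal E^2$. Let $A_1$ be the largest word length in $\mathcal E^2$.

Now fix $A$ and $L$.

\begin{sublemma}\label{sub:h}
There is a continuous equivariant map $h:P_A\to\Teich$ such that, whenever $z$ lies in a simplex of $P_A$ with a vertex $(g,i)$, the number $|d(gc,\sys h(z))-L|$ is bounded in terms of $A$ alone.
\end{sublemma}

\begin{proof}
The action on the simplices of $P_A$ is free, and $\partial\CS$ is $(n-1)$-connected by Theorem \ref{thm:gabai}. So we can build a continuous equivariant map $\beta:P_A\to\partial\CS$ one orbit of simplices at a time.

For $z\in P_A$ choose, equivariantly, a curve $o(z)=gc$, where $(g,i)$ is a vertex of the smallest simplex containing $z$. On each simplex, $o$ varies by an amount bounded in terms of $A$. There are finitely many orbits of simplices and $\beta$ is uniformly continuous on each. We may therefore pass to an iterated barycentric subdivision so fine that adjacent vertices $z,z'$ have Gromov product $(\beta(z)\mid\beta(z'))_{o(z)}\ge L$.

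For each vertex $z$ of the subdivision choose a curve $y(z)$ with $d(o(z),y(z))\ge L$ and $(y(z)\mid\beta(z))_{o(z)}\ge L$. Let $\gamma(z)$ be the vertex at distance $L$ from $o(z)$ on a geodesic to $y(z)$. Let $h(z)\in\Teich$ be a point whose unique shortest curve is $\gamma(z)$. Make all these choices equivariantly. By hyperbolicity, $d(\gamma(z),\gamma(z'))$ is bounded in terms of $A$ for adjacent $z,z'$.

The vertices of each simplex of a barycentric subdivision carry a natural order, which $G$ preserves. Extend $h$ over the simplex $z_0<\dots<z_i$ by coning its values on the face $z_0<\dots<z_{i-1}$ to $h(z_i)$ along Teichm\"uller geodesics. These geodesics are unique and depend continuously on their endpoints, so $h$ is continuous and equivariant. Applying Theorem \ref{thm:shadow} at most $n$ times shows that $\sys\circ h$ maps this simplex into a ball about $\gamma(z_0)$ whose radius depends only on $A$. Since $d(o(z_0),\gamma(z_0))=L$, the claim follows.
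\end{proof}

Put $e=\omega\circ h\circ\hat f$. Property (2) follows from Sublemma \ref{sub:h}.

The point $f(x)^{-1}h(\hat f(x))$ lies in the image under $h$ of a fixed finite subcomplex. By Fact \ref{fact:siegel}, a compact set meets only finitely many translates of $\Omega$. So $f(x)^{-1}e(x)$ lies in a fixed finite set, which proves (1).

Finally, give $P_A$ the path metric in which simplices are regular with unit sides. The invariant open cover $\{h^{-1}(g\Omega)\}$ has a positive Lebesgue number, by cocompactness. The map $\hat f$ is $(C/s)$-Lipschitz with $C=C(n)$. So there is $\Lambda$, independent of $s$ and $f$, such that $h\hat f(x)$ and $h\hat f(y)$ lie in a common translate of $\Omega$ whenever $|x-y|\le s/\Lambda$. Thus $e$ is $(s/\Lambda,A_1)$-controlled.
\end{proof}

\section{Twisting a cube}\label{sec:twist}

\subsection{Organization}
We first map $P_{A_1}$ to the curve complex without collapsing any simplex. This is the step that limits the dimension to $k(\Sigma)$. We then use the resulting multicurves to twist a preliminary cube. All constants in this section depend only on $\Sigma$.

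\subsection{A map to the curve complex}

\begin{lemma}\label{lem:CM}
The complex $\CS$ is $(n-1)$-connected, and the link of each $i$-simplex is $(n-i-2)$-connected.
\end{lemma}

\begin{proof}
For any hyperbolic surface $S$ of finite type put $k(S)=|\chi(S)|-\eta(S)$, where $\eta(S)$ is $1$ in genus zero, $-1$ for closed surfaces, and $0$ otherwise. This agrees with the table in the introduction. The complex of disjoint curves on $S$ is $(k(S)-2)$-connected \cite[Theorem 3.5]{Harer}, which gives the first claim.

Cutting along one curve preserves the total Euler characteristic and raises the sum of $\eta$ over the components by at most one. Indeed, a closed surface yields only pieces of positive genus, any other surface of positive genus yields at most one piece of genus zero, and a surface of genus zero yields two pieces. So after cutting along $i+1$ curves, the sum of $k$ over the components is at least $k(\Sigma)-i-1=n-i$. The link is the join of the curve complexes of the components, so it is $(n-i-2)$-connected.
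\end{proof}

\begin{lemma}\label{lem:phi}
There are an invariant PL triangulation $P^*$ refining $P_{A_1}$ and an equivariant simplicial map $\varphi:P^*\to\CS$ that is injective on each simplex.
\end{lemma}

\begin{proof}
We use \cite[Theorem 2.4]{GRW}. For a complex satisfying the conclusion of Lemma \ref{lem:CM} and $i\le n$, it says that a simplexwise injective simplicial map from a PL triangulation of $S^{i-1}$ extends to such a map from a PL triangulation of the $i$-disk. Define $\varphi$ equivariantly on the vertices of $P_{A_1}$. Then apply this theorem to one simplex in each orbit, in order of increasing dimension, and extend equivariantly.
\end{proof}

Fix $\varphi$. Given an $(s,A_1)$-controlled function $e$, pull back $P^*$ by $\hat e$ to get a triangulation $\Tri$ of $Q$ refining $\Delta_s$. Each vertex $v$ of $\Tri$ has a curve $a(v)=\varphi(\hat e(v))$ and a barycentric coordinate function $\lambda_v:Q\to[0,1]$. The vertices of a simplex have distinct, disjoint curves.

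There are finitely many orbits of simplices in $P^*$, and PL homeomorphisms of compact polyhedra are bi-Lipschitz. Hence there are an integer $\kappa$ and a finite set of curves $\F_0\ni c$, independent of $s$ and $e$, such that:
\begin{enumerate}
\item[(S1)] Each $s$-cube contains at most $\kappa$ simplices of $\Tri$, counting all dimensions, and each simplex meets at most $\kappa$ simplices.
\item[(S2)] Each $\lambda_v$ is $(\kappa/s)$-Lipschitz. If $x$ and $y$ lie in a simplex $\tau$, then $|x-y|\le\kappa s\max_{v\in\tau}|\lambda_v(x)-\lambda_v(y)|$.
\item[(S3)] If $x$ lies in a simplex with vertex $v$, then $a(v)\in e(x)\F_0$.
\end{enumerate}

\subsection{The twist}

\begin{cons}\label{cons:twist}
Let $e$ be as above, let $K$ be a positive integer, and give each vertex $v$ of $\Tri$ a \emph{weight} $\theta(v)\in[1,3]$. For a curve $a$ and $x\in Q$ put
\[
w_a(x)=\sum_{v:\,a(v)=a}\frac{\lambda_v(x)}{\theta(v)},\qquad t_a(x)=\lfloor Kw_a(x)\rfloor .
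\]
The set $\sigma(x)=\{a:w_a(x)>0\}$ is a multicurve with at most $n+1$ components. Define
\[
W(x)=\prod_{a\in\sigma(x)}T_a^{t_a(x)},\qquad f(x)=W(x)e(x).
\]
\end{cons}

If $x$ lies in a simplex $\tau$, then $w_{a(v)}(x)=\lambda_v(x)/\theta(v)$ for each vertex $v$ of $\tau$, and all other $w_a(x)$ vanish. So each $w_a$ is $(\kappa/s)$-Lipschitz, and $w$ maps $\tau$ into the hyperplane
\begin{equation}\label{eq:hyperplane}
\sum_{v\in\tau}\theta(v)\,w_{a(v)}=1 .
\end{equation}

\begin{lemma}\label{lem:twist}
There is a constant $A_2=A_2(\Sigma)$ such that, for all choices in Construction \ref{cons:twist}:
\begin{enumerate}
\item $\sigma(x)\subset e(x)\F_0$ and $\sigma(x)\subset f(x)\F_0$;
\item $d_G(e(x),f(x))\le A_2K$;
\item $f$ is $(s/K,A_2)$-controlled.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (S3), because $W(x)$ fixes the curves of $\sigma(x)$. The element $e(x)^{-1}W(x)e(x)$ is a product of at most $n+1$ powers of twists about curves of $\F_0$, with exponents at most $K$. This gives (2).

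For (3), let $|x-y|\le s/K$. Then $|t_a(x)-t_a(y)|\le\kappa+1$ for all $a$. Put $W_0=\prod_aT_a^{\min(t_a(x),t_a(y))}$. Then $W(x)=W_0V$, where $V$ is a product of at most $n+1$ powers of twists about curves of $e(x)\F_0$, with exponents at most $\kappa+1$. So $d_G(f(x),W_0e(x))=d_G(Ve(x),e(x))$ is bounded in terms of $\Sigma$. The same holds for $y$, and $d_G(W_0e(x),W_0e(y))\le A_1$.
\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{Organization}
We alternate Proposition \ref{prop:prelim} with Construction \ref{cons:twist}. Lemma \ref{lem:diverge} shows that two points of $Q$ that are twisted differently give diverging rays. Lemma \ref{lem:main} chooses the weights so that this happens at the right time. Together they prove Theorem \ref{thm:lower}.

\subsection{The construction}

We fix constants in the following order, rounding up to integers where convenient.
\begin{enumerate}
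\item[(a)] Let $D$ be given by Proposition \ref{prop:prelim} for $A=A_2$. Put $D_1=D+2\diam\F_0$ and $L=3D_1+5$. Let $B$ and $\Lambda$ be the resulting constants.
\item[(b)] Let $\F=\{gz: d_G(1,g)\le B,\ z\in\F_0\}$. By (P2) there is $C_1$ with $d_a(z,z')\le C_1$ whenever $z,z'\in\F$ both cross $a$. Put
\[
C_2=2C_1+C_0,\qquad \Theta=2C_2+2M,\qquad E=\Theta+\kappa+1 .
\]
\item[(c)] Put $N=(n+1)\kappa(6\kappa E+2)^n$, $J=N^2$ and $\nu=2^nN^2\kappa\Lambda^n$.
\item[(d)] Choose $\theta^0_1,\dots,\theta^0_\nu\in[1,3/2]$ and $\theta^1_1,\dots,\theta^1_\nu\in[2,3]$ so that these $2\nu$ numbers are algebraically independent over $\mathbb Q$. Call a square matrix of size at most $n+2$ \emph{generic} if its last column consists of ones and its other entries are distinct members of this list. Its determinant is a nonzero integer polynomial in those entries, so it is invertible. There are finitely many generic matrices. Let $\zeta\ge1$ bound the operator norms of their inverses, for the supremum norm.
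\item[(e)] Choose an integer $K>6(n+1)\max\{\zeta E,\ \Theta+C_2+4M+1\}$, and put $\rho=1/(\Lambda K)$.
\end{enumerate}

Let $f_0$ be the constant map to the identity, and put $\sigma_0(x)=\{c\}$. Suppose that $f_{j-1}$ is $(\rho^{j-1},A_2)$-controlled. Proposition \ref{prop:prelim} gives a $(\rho^{j-1}/\Lambda,A_1)$-controlled function $e_j$, with associated triangulation $\Tri_j$. Once weights are chosen on $\Tri_j$, Construction \ref{cons:twist} gives $w^j$, $t^j$, $\sigma_j$, $W_j$ and a $(\rho^j,A_2)$-controlled function $f_j=W_je_j$. We call this \emph{stage $j$}. The weights may be arbitrary until Section \ref{sec:main}.

By Proposition \ref{prop:prelim}(2) and Lemma \ref{lem:twist}(1),
\begin{equation}\label{eq:step}
3\le L-D_1\le d(b,a)\le L+D_1\qquad\text{for } b\in\sigma_{j-1}(x),\ a\in\sigma_j(x).
\end{equation}
Put $a_0(x)=c$. For $j\geq1$, let $a_j(x)$ be a curve $a$ maximizing $w^j_a(x)$. This maximum is at least $1/(3(n+1))$, so
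\begin{equation}\label{eq:dominant}
t^j_{a_j(x)}(x)>\Theta+C_2+4M .
\end{equation}

\subsection{Diverging rays}

Annular projections recover the twisting powers.

\begin{lemma}\label{lem:angle}
Let $b\in\sigma_{j-1}(x)$ and $b'\in\sigma_{j+1}(x)$, and let $a$ be any curve crossing both. Then $|d_a(b,b')-t^j_a(x)|\le C_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:twist}(1) and Proposition \ref{prop:prelim}(1), the set $e_j(x)\F$ contains $b$ and $\sigma_j(x)$. Likewise $f_j(x)\F$ contains $\sigma_j(x)$ and $b'$. It also contains $W_j(x)b$.

If $a$ crosses some $z\in\sigma_j(x)$, then $t^j_a(x)=0$ and $d_a(b,b')\le d_a(b,z)+d_a(z,b')\le2C_1$. Otherwise $W_j(x)$ fixes $a$, so $W_j(x)b$ crosses $a$ and $d_a(W_j(x)b,b')\le C_1$. The claim then follows from (P3).
\end{proof}

Together with \eqref{eq:dominant}, this gives
\begin{equation}\label{eq:big}
d_{a_j(x)}(b,a_{j+1}(x))>4M\qquad\text{for all } b\in\sigma_{j-1}(x).
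\end{equation}
So Lemma \ref{lem:chain} shows that
\begin{equation}\label{eq:ray}
d(a_j(x),a_l(x))\ge l-j\qquad\text{for } l\ge j .
\end{equation}

\begin{definition}
Points $x,y\in Q$ \emph{agree at stage $j\ge1$} if $|t^j_a(x)-t^j_a(y)|\le\Theta$ for every curve $a$. All pairs agree at stage $0$. Two points \emph{agree through stage $j$} if they agree at stages $0,\dots,j$.
\end{definition}

By \eqref{eq:dominant}, if $x$ and $y$ agree at stage $j$, then $a_j(x)\in\sigma_j(y)$.

\begin{lemma}\label{lem:diverge}
Suppose $x$ and $y$ agree at stage $j-1$ but not at stage $j$. Then
\[
d(a_i(x),a_l(y))\ge(i-j)+(l-j)\qquad\text{for all } i,l>j .
\]
\end{lemma}

\begin{proof}
Let $b=a_{j-1}(x)$, which lies in $\sigma_{j-1}(x)\cap\sigma_{j-1}(y)$. Choose $a$ with $|t^j_a(x)-t^j_a(y)|>\Theta$. Then $a\in\sigma_j(x)\cup\sigma_j(y)$, so $3\le d(b,a)\le L+D_1$. We check that Lemma \ref{lem:chain} applies to the sequence
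\[
a_i(x),\dots,a_{j+1}(x),\ a,\ a_{j+1}(y),\dots,a_l(y).
\]
By \eqref{eq:step} and \eqref{eq:big}, only the conditions involving $a$ need proof.

Let $u\in\{x,y\}$ and $z=a_{j+1}(u)$. Lemma \ref{lem:chain} applies to $b,a_j(u),z$, and gives
\[
d(b,z)\ge2(L-D_1)-2=L+D_1+3 .
\]
Hence $d(a,z)\ge3$. Moreover \eqref{eq:shield} gives $d_z(b,a)\le M$ and $d_z(b,a_j(u))\le M$. Therefore
\[
d_z(a,a_{j+2}(u))\ge d_z(a_j(u),a_{j+2}(u))-2M>2M .
\]
Finally, $a$ crosses $b$, $a_{j+1}(x)$ and $a_{j+1}(y)$. Applying Lemma \ref{lem:angle} to both $x$ and $y$, we get
\[
d_a(a_{j+1}(x),a_{j+1}(y))\ge|t^j_a(x)-t^j_a(y)|-2C_2>2M. \qedhere
\]
\end{proof}

\subsection{Main lemma}\label{sec:main}

\begin{lemma}\label{lem:main}
The weights can be chosen so that, for every $j$, any two points $x,y$ that agree through stage $j$ satisfy $|x-y|\le\rho^{j-2J}$.
\end{lemma}

\begin{proof}
Call a $\rho^j$-cube a \emph{level $j$ cube}. Two level $j$ cubes are \emph{linked} if some point of one agrees through stage $j$ with some point of the other. Cubes that intersect are linked. In particular, each cube is linked to itself. We choose the weights inductively, maintaining the following property.
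\begin{itemize}
\item[$(*_j)$] Each level $j$ cube is linked to at most $N$ level $j$ cubes.
\end{itemize}
There is only one level $0$ cube, so $(*_0)$ holds. Let $j\ge1$, and assume the property at all lower levels. We give each vertex of $\Tri_j$ a label and a bit.

\emph{Labels.} Say that two distinct vertices of $\Tri_j$ \emph{conflict} if they lie in level $j-1$ cubes that are linked to a common cube. A vertex lies in at most $2^n$ level $j-1$ cubes, and by (S1) each such cube contains at most $\kappa\Lambda^n$ vertices. So by $(*_{j-1})$, each vertex conflicts with fewer than $\nu$ others. Greedily choose labels $\ell(v)\in\{1,\dots,\nu\}$ so that conflicting vertices have different labels.

\emph{Bits.} Write $j=j_0+i$, where $j_0$ is a multiple of $J$ and $1\le i\le J$. By $(*_{j_0})$, we can greedily give each level $j_0$ cube a \emph{type} in $\{1,\dots,J\}$ so that distinct cubes linked to a common cube have different types. This is done once for each $j_0$. Put $\epsilon(v)=1$ if $v$ lies in a level $j_0$ cube of type $i$, and $\epsilon(v)=0$ otherwise.

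The weight of $v$ is $\theta(v)=\theta^{\epsilon(v)}_{\ell(v)}$.

To verify $(*_j)$, fix a level $j$ cube $R$ and a point $x_0\in R$. Let $Y$ be the set of points that agree through stage $j$ with some point of $R$. Write $w=w^j$ and $\delta=E/K$. The triangulation $\Tri_j$ is built at scale $s=\rho^{j-1}/\Lambda=K\rho^j$, so $w_a$ varies by at most $\kappa/K$ on $R$. Hence
\begin{equation}\label{eq:close}
|w_a(y)-w_a(x_0)|\le\delta\qquad\text{for all $y\in Y$ and all curves $a$.}
\end{equation}

\begin{sublemma}\label{sub:generic}
There do not exist $n+2$ pairwise disjoint $n$-simplices of $\Tri_j$ that all meet $Y$.
\end{sublemma}

\begin{proof}
Let $R^-$ be the level $j-1$ cube containing $R$. An $n$-simplex meeting $Y$ lies in a level $j-1$ cube, and that cube is linked to $R^-$. So distinct vertices of such simplices conflict, and have distinct weights.

Let $b_1,\dots,b_r$ be the curves $a$ with $w_a(x_0)>\delta$. Then $1\le r\le n+1$. Suppose an $n$-simplex $\tau$ contains a point $y\in Y$. By \eqref{eq:close}, each $w_{b_q}(y)$ is positive, so $b_q=a(v_{\tau,q})$ for a unique vertex $v_{\tau,q}$ of $\tau$. Every other vertex $v$ of $\tau$ has $w_{a(v)}(y)\le2\delta$. Comparing with \eqref{eq:hyperplane} at $y$, we obtain
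\[
\Big|\sum_{q=1}^r\theta(v_{\tau,q})\,w_{b_q}(x_0)-1\Big|\le6(n+1)\delta .
\]
Suppose there are $r+1$ pairwise disjoint such simplices. The rows $(\theta(v_{\tau,1}),\dots,\theta(v_{\tau,r}),1)$ then form a generic matrix. It sends the vector $(w_{b_1}(x_0),\dots,w_{b_r}(x_0),-1)$, of norm at least $1$, to a vector of norm at most $6(n+1)\delta$. So $1\le6(n+1)\zeta E/K$, contrary to the choice of $K$.
\end{proof}

\begin{sublemma}
Property $(*_j)$ holds.
\end{sublemma}

\begin{proof}
Take a maximal family of pairwise disjoint $n$-simplices meeting $Y$. By Sublemma \ref{sub:generic} and (S1), at most $(n+1)\kappa$ simplices meet a member of this family. So at most $(n+1)\kappa$ of the $n$-simplices meet $Y$.

Let $\tau$ be one of them and let $y,y'\in\tau\cap Y$. By \eqref{eq:close}, we have $|\lambda_v(y)-\lambda_v(y')|\le6\delta$ for every vertex $v$ of $\tau$. Then (S2) gives $|y-y'|\le6\kappa\delta s=6\kappa E\rho^j$. So $\tau\cap Y$ meets at most $(6\kappa E+2)^n$ level $j$ cubes. Every cube linked to $R$ meets $Y$, so there are at most $N$ of them.
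\end{proof}

This completes the choice of the weights. We have not yet used the bits.

\begin{sublemma}\label{sub:bits}
If $j_0\geq0$ is a multiple of $J$, and $x,y$ agree through stage $j_0+J$, then $|x-y|\le2\rho^{j_0}$.
\end{sublemma}

\begin{proof}
Choose level $j_0$ cubes $R\ni x$ and $R'\ni y$. They are linked, and it suffices to show that they intersect. Suppose not, and let $i$ be the type of $R$. A cube of type $i$ meeting $R'$ would be distinct from $R$, and both would be linked to $R'$. So there is no such cube.

Thus at stage $j=j_0+i$, all vertices in $R$ have weight at least $2$, and all vertices in $R'$ have weight at most $3/2$. Both cubes are subcomplexes of $\Tri_j$, so
\[
\sum_aw^j_a(x)\le\frac12,\qquad\sum_aw^j_a(y)\ge\frac23 .
\]
Hence some $a\in\sigma_j(y)$ has $w^j_a(y)-w^j_a(x)\ge1/(6(n+1))$. By the choice of $K$, the points $x$ and $y$ do not agree at stage $j$. This is a contradiction.
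\end{proof}

The lemma is trivial for $j<J$. For $j\ge J$, apply Sublemma \ref{sub:bits} to the multiple $j_0$ of $J$ with $j-2J<j_0\le j-J$, and use $\rho\le1/2$.
\end{proof}

\subsection{Proving Theorem \ref{thm:lower}}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Choose the weights as in Lemma \ref{lem:main}. In the upper half space model $\mathbb R^n\times(0,\infty)$ of $\HH^{n+1}=\HH^{k(\Sigma)}$, define
\[
\Phi(x,\rho^j)=f_j(x)\qquad(x\in Q,\ j\ge0).
\]
Consider two points $(x,\rho^i)$ and $(y,\rho^l)$ with $i\le l$. Let $q\ge0$ be the largest integer at most $i$ with $|x-y|\le\rho^q$. Up to a bounded additive error, the hyperbolic distance between the two points is $(i+l-2q)\log(1/\rho)$.

We have $d_G(f_{j-1}(x),f_j(x))\le B+A_2K$ for all $j$, and $f_q$ is $(\rho^q,A_2)$-controlled. Hence
\begin{equation}\label{eq:upper}
d_G(f_i(x),f_l(y))\le(B+A_2K)(i+l-2q)+A_2 .
\end{equation}

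For the reverse estimate, let $j\le i$ be maximal such that $x$ and $y$ agree through stage $j$. Lemma \ref{lem:main} gives $q\ge j-2J$. If $j\le i-2$, then Lemma \ref{lem:diverge}, applied at stage $j+1$, gives
\[
d(a_i(x),a_l(y))\ge i+l-2j-2 .
\]
If $j\ge i-1$, then $d(a_i(x),a_j(y))\le L+D_1+1$, by \eqref{eq:step} and because $a_j(x)\in\sigma_j(y)$. So \eqref{eq:ray} gives
\[
d(a_i(x),a_l(y))\ge l-j-L-D_1-1\ge i+l-2j-L-D_1-2 .
\]
Since $a_i(x)\in f_i(x)\F_0$ and $a_l(y)\in f_l(y)\F_0$, in both cases
\begin{equation}\label{eq:lower}
d(f_i(x)c,f_l(y)c)\ge i+l-2q-C,
\end{equation}
where $C$ does not depend on the two points.

The orbit map is Lipschitz. So \eqref{eq:upper} and \eqref{eq:lower} show that $\Phi$ and its composition with the orbit map are both quasi-isometric embeddings. The domain of $\Phi$ is coarsely dense in $Q\times(0,1]$, so $\Phi$ extends to that region with the same properties.

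The region $Q\times(0,1]$ contains hyperbolic balls of every radius. Fix a point $o\in\HH^{n+1}$. Precomposing with isometries and postcomposing with left translations, we obtain maps $\Phi_r$ from the ball of radius $r$ about $o$ to $G$. They satisfy $\Phi_r(o)=1$ and obey the above estimates with uniform constants. Balls in $G$ are finite, so some subsequence is eventually constant at each point of a countable net in $\HH^{n+1}$. The limit obeys the same estimates on the net, and extends to the required embedding of $\HH^{n+1}$.
\end{proof}

\section{The upper bound}\label{sec:upper}

\subsection{Organization}
We show that a hyperbolic space of dimension at least two in $\CS$ has bounded subsurface projections, and deduce that it lifts to $G$. Rafi and Schleimer use connectivity in a similar way to bound projections in \cite{RS}. Theorem \ref{thm:upper} then follows from a theorem of Sauer.

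\subsection{Lifting to the mapping class group}

Let $\mu$ be the set of curves in a complete clean marking containing $c$. For a subsurface $Y$, let $\pi_Y(g)$ be the projection of $g\mu$ to $Y$, and let $d_Y(g,g')=\diam(\pi_Y(g)\cup\pi_Y(g'))$. We use two known results.
\begin{enumerate}
\item[(U1)] (\cite[Theorem 6.12]{MMII}) For every $R$ there is $C$ such that, if $d_Y(g,g')\le R$ for all proper subsurfaces $Y$, then $d_G(g,g')\le C\,d(gc,g'c)+C$.
\item[(U2)] (\cite[Section 3]{BM}) Any $g_1,g_2,g_3\in G$ have a \emph{centroid} $g\in G$. This means that for every $Y$, including $\Sigma$, the set $\pi_Y(g)$ is uniformly close to each side of a geodesic triangle with vertices in $\pi_Y(g_1),\pi_Y(g_2),\pi_Y(g_3)$.
\end{enumerate}

\begin{proposition}\label{prop:lift}
If $m\ge2$ and $\HH^m$ embeds quasi-isometrically in $\CS$, then it embeds quasi-isometrically in $G$.
\end{proposition}

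\begin{proof}
There are finitely many orbits of curves, so we may assume that the embedding has the form $x\mapsto g_xc$ with $g_x\in G$.

\begin{sublemma}\label{sub:cobounded}
There are constants $r_0,r_1$ such that, for every proper subsurface $Y$, there is an open ball $B_Y\subset\HH^m$ of radius $r_0$ with $d_Y(g_x,g_y)\le r_1$ for all $x,y\notin B_Y$.
\end{sublemma}

\begin{proof}
Let $b$ be an essential boundary curve of $Y$. Center $B_Y$ at a point $z$ minimizing $d(g_zc,b)$. Then $d(g_xc,b)\ge\frac12d(g_xc,g_zc)$ for all $x$. So by taking $r_0$ large, independently of $Y$, we can make $d(g_xc,b)$ as large as we like for all $x\notin B_Y$.

Suppose $x,y\notin B_Y$ are either at distance at most $1$ or joined by a geodesic that avoids $B_Y$. By stability of quasi-geodesics, if $r_0$ is large then all geodesics between curves of $g_x\mu\cup g_y\mu$ stay at distance at least $2$ from $b$. Theorem \ref{BGI} then gives $d_Y(g_x,g_y)\le M$.

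Any point outside $B_Y$ is joined to the sphere $\partial B_Y$ by a radial geodesic that avoids $B_Y$. Since $m\ge2$, any two points of this sphere are joined within it by a path of length at most $\pi\sinh r_0$. So we may take $r_1=M(\pi\sinh r_0+3)$.
\end{proof}

For $x\in\HH^m$ choose points $x_1,x_2,x_3$ within $6r_0$ of $x$ that are pairwise more than $2r_0$ apart. Let $\Psi(x)$ be a centroid of $g_{x_1},g_{x_2},g_{x_3}$. By (U2) with $Y=\Sigma$, the distance $d(\Psi(x)c,g_xc)$ is uniformly bounded.

If $Y$ is proper, then at least two of the $x_i$ lie outside $B_Y$. By (U2) and Sublemma \ref{sub:cobounded}, the projection $\pi_Y(\Psi(x))$ is uniformly close to $\bigcup_{y\notin B_Y}\pi_Y(g_y)$. This set has diameter at most $r_1$ and does not depend on $x$. Hence $d_Y(\Psi(x),\Psi(x'))$ is bounded independently of $x$, $x'$ and $Y$.

By (U1), the map $\Psi$ is coarsely Lipschitz. Its composition with the Lipschitz orbit map is a quasi-isometric embedding, so $\Psi$ is one too.
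\end{proof}

\subsection{Proving Theorem \ref{thm:upper}}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic $m$-manifold, so that $\Gamma$ has cohomological dimension $m$. Let $G'<G$ be a torsion free subgroup of finite index. It has cohomological dimension $\vcd(\Sigma)$ \cite[Theorem 4.1]{Harer}. By Proposition \ref{prop:lift}, $\Gamma$ embeds quasi-isometrically in $G'$.

Sauer \cite[Theorem 1.2]{Sauer} proved that if a countable group of finite cohomological dimension embeds uniformly in another countable group, then its cohomological dimension is at most that of the target. Quasi-isometric embeddings are uniform, so $m\le\vcd(\Sigma)$.
\end{proof}

\end{document}
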